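\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\x}{\mathbf x}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-existence of inertial manifolds]
{The Navier--Stokes equations on $\T^2$ with time dependent forces:
high-frequency tails, superexponential decay and non-existence of inertial manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the two dimensional periodic Navier--Stokes equations. We construct a
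time dependent force, entire in space and bounded with all its derivatives, for
which there is no inertial manifold. Two distinct bounded solutions approach each
other faster than any exponential, and for every $N$ their Fourier modes of order
at most $N$ coincide at some instant. The method is presented first for the
advection-diffusion equation on $\T^2$. There it shows that every initial datum is
dissipated superexponentially by some entire incompressible flow which tends to zero.
Both results rest on an inductive estimate of the high-frequency tails and on the
fact that a weak shear flow moves eigenvalues across every high gap in the spectrum
of the Laplacian. The inertial manifold problem for steady forces is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

The Navier--Stokes equations
\begin{equation}\label{eq:ns}
\left\{\begin{array}{l}
u_t-\nu\De u+(u\cdot\nabla)u+\nabla p=f,\qquad \x=(x,y)\in\T^2=[-\pi,\pi]^2,\\
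\operatorname{div}u=0,\\
u,\ f \text{ periodic, with mean zero,}
\end{array}\right.
\end{equation}
where $\nu>0$, describe a plane viscous flow driven by a force $f$. Their long time
behavior is finite dimensional in several senses. Finitely many Fourier modes
determine the asymptotics of a solution \cite{FP}, and for regular forces the
high-frequency tail of a solution is exponentially small \cite{FT}. An inertial
manifold \cite{FST} would give much more. It would make the tail a Lipschitz function
of the low modes, and reduce \eqref{eq:ns} to a system of ordinary differential equations.

Such manifolds exist for the one dimensional Kuramoto--Sivashinsky equation, and in
general under a spectral gap condition. That theory applies to bounded time dependent
forces as well, see \cite{KS,Ze}. Whether \eqref{eq:ns} has an inertial manifold is a
long-standing problem, see the survey \cite{Ze}. An early attempt, based on the Kwak
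transform, contains an error \cite{KZ2}. The answer is positive if $-\De$ is replaced by
$(-\De)^s$ with $s\ge3/2$ \cite{GG}, or even $s>17/12$ \cite{Guo}. Counterexamples are
known for abstract parabolic equations \cite{EKZ} and for one dimensional
reaction-diffusion-advection systems \cite{KZ1}. In these the nonlinearity is designed
for the purpose, while in \eqref{eq:ns} only the force can be chosen.

Two inequalities are at stake. Write $\|\cdot\|$ for the $L^2$ norm and $P_{\le N}$ for the
projection on the frequencies $|k|\le N$. Suppose that \eqref{eq:ns} has an inertial manifold
which is a Lipschitz graph over these modes. Then the difference $w$ of two solutions bounded
on $\R$ satisfies
\begin{equation}\label{eq:slave}
\|w(t)\|\le C\|P_{\le N}w(t)\|,
\end{equation}
and therefore also
\begin{equation}\label{eq:lower}
\|w(t)\|\ge C^{-1}e^{-Ct}\|w(0)\|,\qquad t\ge0.
\end{equation}
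The known substitute is Kukavica's logarithmic bound for $\|\nabla w\|^2/\|w\|^2$
\cite{Ku}, which allows doubly exponential decay. The corresponding quotient of a single
solution is much better understood, see \cite{CFKM} and the recent proof of the
Bardos--Tartar conjecture in \cite{BLT}.

The same question is of independent interest for a simpler model, the
advection-diffusion equation
\begin{equation}\label{eq:ad}
\left\{\begin{array}{l}
\theta_t+U\cdot\nabla\theta=\nu\De\theta,\qquad \operatorname{div}U=0,\qquad \x\in\T^2,\\
\theta(0,\x)=\theta_0(\x).
\end{array}\right.
\end{equation}
Here too the general lower bound is doubly exponential \cite{Po,MD}. Miles and Doering
\cite{MD} found numerically that the length scale of $\theta$ stays above the Batchelor
scale, which suggests that \eqref{eq:lower} always holds. Exponential lower bounds are
known for flows driven by a non-degenerate noise \cite{HPRY}. Rowan \cite{Ro}
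constructed particular solutions with superexponential decay, with a bounded velocity on
$\T^2$, a Lipschitz velocity on $\T^3$, and a smooth velocity on $\T^4$. This leaves open the
case of smooth velocities in two and three dimensions.

To state our results, put $\|g\|_R=\sum_ke^{R|k|}|\hat g_k|$. We call a function or vector
field $g(t,\x)$ {\it admissible} if
$$
\sup_t\|\p_t^ig(t)\|_R<\infty\qquad\text{for all } i\ge0,\ R\ge0.
$$
In particular $g$ is entire in $\x$, and all its derivatives are bounded. We say that $g$
{\it fades} if each of the norms $\|\p_t^ig(t)\|_R$ tends to zero as $t\to+\infty$.

\begin{theorem}\label{th:1}
Let $\nu>0$, and let $\theta_0\in L^2(\T^2)$ be nonzero, with mean zero. Then there is an
admissible, fading, divergence free field $U$ on $[0,\infty)\times\T^2$ such that the
solution of \eqref{eq:ad} satisfies $\theta(t)\ne0$ for all $t$ and
$$
\lim_{t\to\infty}\frac1t\log\|\theta(t)\|=-\infty .
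$$
Moreover, for every $N$ there is a time $t_N$ with $P_{\le N}\theta(t_N)=0$.

Given $\ve,R>0$, there is a trigonometric polynomial $\theta_0$ for which one can also
arrange $\sup_t\|U(t)\|_R\le\ve$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item At time $t_N$ the length scale $\|\theta\|_{H^{-1}}/\|\theta\|$ is at most $1/N$. So
no lower bound of Batchelor type holds for all smooth flows, even for small analytic ones.
\item Adding dummy variables gives examples on $\T^d$ for every $d\ge2$.
\item The proof gives no explicit rate of decay.
\end{itemize}

For the Navier--Stokes equations we obtain the following.

\begin{theorem}\label{th:2}
Let $\nu>0$. There are an admissible, fading force $f$ on $\R\times\T^2$, and two
admissible solutions $u_+,u_-$ of \eqref{eq:ns} on $\R\times\T^2$ with this force,
such that $u_+(t)\ne u_-(t)$ for all $t$ and
$$
\lim_{t\to\infty}\frac1t\log\|u_+(t)-u_-(t)\|=-\infty .
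$$
Moreover, for every $N$ there is a time $t_N$ with
$P_{\le N}u_+(t_N)=P_{\le N}u_-(t_N)$.
\end{theorem}

Thus \eqref{eq:slave} and \eqref{eq:lower} both fail. Let $I$ be $\R$ or a half-line. An
inertial manifold on $I$ is a family of sets $\M(t)\subset L^2$, $t\in I$, which has, among
others, the following two properties.
\begin{itemize}
\item[(a)] There is a bounded linear operator $P$ of finite rank such that
$\|a-b\|\le\|P(a-b)\|$ for all $t\in I$ and $a,b\in\M(t)$.
\item[(b)] For each $\rho>0$ there is a function $\alpha_\rho$, tending to zero at infinity, such that
$\operatorname{dist}(u(t),\M(t))\le\alpha_\rho(t-s)$ whenever $s\le t$ lie in $I$ and $u$ is a
solution with $\|u(s)\|\le\rho$.
\end{itemize}
Property (a) holds for uniformly Lipschitz graphs over a finite dimensional space, with the
Lipschitz constant absorbed in $P$. The usual definition also asks for invariance and for an
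exponential rate in (b). We shall not need either.

\begin{corollary}\label{cor:1}
For the force $f$ of Theorem \ref{th:2}, the equations \eqref{eq:ns} have no inertial manifold
on $\R$. There is also an admissible force $F$ for which they have no inertial manifold on
any half-line.
\end{corollary}

\noindent{\bf Remarks on Theorem \ref{th:2} and Corollary \ref{cor:1}}
\begin{enumerate}
\item Our forces are neither steady nor periodic in time, and those two cases remain open.
The corollary does show that an inertial manifold cannot be obtained from bounds on the force
alone, in any Sobolev or analytic norm, as it is under the spectral gap condition.
\item The tails of $u_+$ and $u_-$ decay faster than any exponential in the frequency,
uniformly in time. It is only relative to $u_+-u_-$ that they fail to be small.
\end{enumerate}

We now describe the proof and its debts. From Stanislavova and Stefanov \cite{SS} we take
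the idea that a bound on the $L^2$ norm controls all high-frequency tails, through a
differential inequality which links each tail to the preceding ones and an induction on the
cutoff. We run their induction with unit steps in place of dyadic ones (Section \ref{sec:tail}).
It has two uses. It allows us to continue eigenfunctions to complex contours, and it turns
a construction made entirely in $L^2$ into an admissible force.

The main new observation is in Section \ref{sec:eig}. Consider the modes $(K,j)$ and $(p,K)$,
with $j$ and $p$ of order $\sqrt K$. A horizontal shear of amplitude about $K^{-1/4}$ lowers the
decay rate of the first by a large multiple of $\sqrt K$, and changes that of the second by much less.
Such modes come within $O(\sqrt K)$ of every level near $K^2$. So the shear reverses the
order of two decay rates across any given high gap in the spectrum of $\De$. The calculation
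uses the classical Liouville transformation for the Mathieu equation.

Once the order is reversed, arbitrarily small perturbations move a solution from one mode to
the other (Section \ref{sec:move}). This principle goes back to Ma\~n\'e's work on Lyapunov
exponents, see \cite{BV}. Moving a solution from mode to mode is also the basis of
\cite{EKZ,KZ1,Ro}, and the exact cancellation of slow modes by a control appears in \cite{Ro}.
The instability used in Section \ref{sec:ns} is that of Meshalkin and Sinai \cite{MS},
see also \cite{Liu}.

\section{Preliminaries}

Rescaling time, velocity and force, we assume $\nu=1$.

\subsection{Fourier series and projections}
We write $g=\sum_k\hat g_ke^{ik\cdot\x}$ and $k\times m=k_1m_2-k_2m_1$. Let $H$ be the space of real $L^2$
functions with mean zero, and $P_{>N}=I-P_{\le N}$. In particular $P_{>N}=I$ for $N<0$. We have
\begin{equation}\label{eq:alg}
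\|gh\|_R\le\|g\|_R\|h\|_R,\qquad \|\nabla g\|_R\le C\|g\|_{R+1}.
\end{equation}
For an integer $K\ge1$, let
$$
H_K=\{\Re(e^{iKx}g(y)):\ g\in L^2(\T;\mathbf C),\ g\text{ odd}\}\subset H.
$$
We regard $H_K$ as a complex vector space through $g$, with the basis $g=\sin ny$, $n\ge1$.

\subsection{The linear equation}
Let $J(a,b)=a_xb_y-a_yb_x$ and $\nabla^\perp=(-\p_y,\p_x)$. For a stream function
$\Psi$ and $\gamma\in\{0,1\}$, consider
\begin{equation}\label{eq:lin}
\om_t-\De\om+\B(\Psi)\om=0,\qquad
\B(\Psi)\om=J(\Psi,\om)+\gamma J(\De^{-1}\om,\De\Psi).
\end{equation}
For $\gamma=0$ this is \eqref{eq:ad} with $U=\nabla^\perp\Psi$. For $\gamma=1$ it is the vorticity
form of the linearization of \eqref{eq:ns} at $U$. Sections \ref{sec:tail}--\ref{sec:move} apply to both.
A direct computation gives
\begin{equation}\label{eq:symbol}
\B(e^{im\cdot\x})e^{ik\cdot\x}=-(m\times k)\Big(1-\gamma\frac{|m|^2}{|k|^2}\Big)e^{i(k+m)\cdot\x}.
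\end{equation}
The coefficient is at most $|m|^3\min(|k|,|k+m|)$ in modulus. Hence
\begin{equation}\label{eq:B}
\|\B(\Psi)\om\|+\|\B(\Psi)^*\om\|\le C\|\Psi\|_1\|\nabla\om\|,\qquad
\|e^{t\De}\B(\Psi)\|_{H\to H}\le Ct^{-1/2}\|\Psi\|_1 .
\end{equation}
By the second bound, the Duhamel series for the solution operator of \eqref{eq:lin} converges in
operator norm. So this operator depends smoothly on any finite number of parameters entering $\Psi$
linearly.

We also use the classical backward uniqueness theorem, see \cite{BT}. It says that a solution of
$\|\om_t-\De\om\|\le C\|\nabla\om\|$ on a time interval, which vanishes at the final time,
vanishes identically. By \eqref{eq:B}, the solution operators of \eqref{eq:lin} and their adjoints
are injective.

\subsection{Shear flows and their spectral projections}\label{sec:shear}
For $\Psi=-A\sin y$, $A\ge0$, equation \eqref{eq:lin} reads $\om_t+L_A\om=0$, where
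$$
L_A=-\De+A\cos y\,\p_x(1+\gamma\De^{-1}).
$$
This operator is sectorial, with compact resolvent. We call $\ell$ a {\it regular level} for $L_A$
if it is not the real part of an eigenvalue. All real numbers outside a discrete set are regular.
For such $\ell$, let $\Pi=\Pi_{A,\ell}$ be the Riesz projection on the eigenvalues with real part less
than $\ell$. It has finite rank, and there are $C,\delta>0$ with
\begin{equation}\label{eq:dich}
\|e^{-tL_A}(I-\Pi)\|\le Ce^{-(\ell+\delta)t},\qquad
\|e^{tL_A}\Pi\|\le Ce^{(\ell-\delta)t},\qquad t\ge0,
\end{equation}
see \cite[Section 1.5]{He}. Note that $\Pi_{0,\ell}$ is the orthogonal projection on the frequencies $|k|^2<\ell$.

The operators $L_A$ and $\Pi_{A,\ell}$ preserve $H_K$ and are complex linear there. On $H_K$,
\begin{equation}\label{eq:sector}
L_Ag=K^2g-g''+iKA\cos y\,\big(g-\gamma(K^2-\p_y^2)^{-1}g\big).
\end{equation}
The last term is an operator of norm at most $KA$. So the spectrum of $L_A$ on $H_K$ lies
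within distance $KA$ of the set $\{K^2+n^2:n\ge1\}$. Consequently, $\dim\Pi_{A,\ell}H_K$ stays constant when
$A$ and $\ell$ vary continuously, as long as no eigenvalue on $H_K$ has real part $\ell$.

Finally, fix a smooth function $r:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Let
$S_A^+$ and $S_A^-$ be the solution operators of \eqref{eq:lin} over $[0,1]$ for
$\Psi=-Ar(t)\sin y$ and $\Psi=-Ar(1-t)\sin y$ respectively. They switch the shear on and off.
They too preserve each $H_K$ and are complex linear there, and $S_0^\pm=e^\De$.

\section{Estimates of the high-frequency tails}\label{sec:tail}

\begin{proposition}\label{prop:tail}
Let $\Psi$ be admissible on $\R\times\T^2$, and let $\om$ solve \eqref{eq:lin} on $\R$. Suppose that
$\sup_te^{\kappa t}\|\om(t)\|<\infty$ for some $\kappa\in\R$. Then for every $R>0$ there is $M$ such that
\begin{equation}\label{eq:tail}
\|P_{>N}\om(t)\|\le Me^{-RN}e^{-\kappa t}\qquad\text{for all } t\in\R \text{ and all integers } N.
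\end{equation}
Moreover, $\sup_te^{\kappa t}\|\p_t^i\om(t)\|_R<\infty$ for all $i$ and $R$.
\end{proposition}

\begin{proof}
Put $I_N(t)=\|P_{>N}\om(t)\|^2$, and take the scalar product of \eqref{eq:lin} with $P_{>N}\om$.
By \eqref{eq:symbol}, the mode $m$ of $\Psi$ feeds the tail $|k|>N$ only from the tail $|k|>N-|m|$. Therefore
$$
\frac12I_N'+\|\nabla P_{>N}\om\|^2\le G_N\|\nabla P_{>N}\om\|,\qquad
G_N=\sum_{m\ne0}|m|^3|\hat\Psi_m|\,I_{\lfloor N-|m|\rfloor}^{1/2}.
$$
For $N\ge0$, Young's inequality gives
\begin{equation}\label{eq:rec}
I_N'+N^2I_N\le G_N^2.
\end{equation}
Since $|m|\ge1$, only tails of index less than $N$ appear on the right.

Let $B=\sup_t\sum_m|m|^3e^{R(|m|+1)}|\hat\Psi_m(t)|$. Choose an integer $N_0\ge1$ with
$N_0^2>B^2+2\kappa$, and put $M=e^{RN_0}\sup_te^{\kappa t}\|\om(t)\|$. Then \eqref{eq:tail} holds
for $N\le N_0$. Let $N>N_0$, and assume \eqref{eq:tail} for all smaller indices. Then
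$G_N\le BMe^{-RN}e^{-\kappa t}$. By \eqref{eq:rec}, the bounded function $Q=e^{2\kappa t}I_N$ satisfies
$$
Q'+(N^2-2\kappa)Q\le B^2M^2e^{-2RN}.
$$
Gronwall's inequality, with the initial time sent to $-\infty$, yields
$$
Q\le\frac{B^2}{N^2-2\kappa}M^2e^{-2RN}\le M^2e^{-2RN}.
$$
This proves \eqref{eq:tail}. Since $R$ is arbitrary, the last assertion follows for $i=0$. For $i\ge1$ it
follows by induction from \eqref{eq:lin} and \eqref{eq:alg}.
\end{proof}

Suppose that $g$ is an eigenfunction of \eqref{eq:sector}, with eigenvalue $\mu$. Proposition \ref{prop:tail},
applied to $\Re(e^{-\mu t}e^{iKx}g)$ with $\kappa=\Re\mu$, shows that $g$ is entire. So is
$(K^2-\p_y^2)^{-1}g$.

\section{Estimates of the eigenvalues for a weak shear flow}\label{sec:eig}

\subsection{The shift of the eigenvalues}
For $A=0$, the $j$-th eigenvalue on $H_K$ is $K^2+j^2$. The shear lowers it by more than $9j$.

\begin{lemma}\label{le:count}
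There is an absolute constant $j_0$ with the following property. If $j_0\le j\le K$ and
$A=9j^{3/2}/K$, then $L_A$ has on $H_K$ at least $j$ eigenvalues, counted with algebraic
multiplicity, whose real parts are less than $K^2+j^2-9j$.
\end{lemma}

\begin{proof}
For small real $\ve$, define $m=m(\ve)$, close to $1$, by
\begin{equation}\label{eq:m}
\frac1{2\pi}\int_0^{2\pi}\sqrt{m-i\ve\cos y}\,dy=1.
\end{equation}
For real $m$, the substitution $y\to y+\pi$ shows that the left side is real and even in $\ve$. It equals
$\sqrt m\,(1+\ve^2/(16m^2)+O(\ve^4))$. By the implicit function theorem, $m(\ve)$ is real and smooth, and
$$
m(\ve)=1-\ve^2/8+O(\ve^4).
$$

Let $0\le\ve\le9j^{-1/2}$, and consider the shear of amplitude $\ve j^2/K$. We claim that for large $j$
it has no eigenvalue on $H_K$ with real part
$$
\ell(\ve)=K^2+j^2m(\ve)+j.
$$
This implies the lemma. Indeed, for $\ve=0$ there are exactly $j$ eigenvalues below
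$\ell(0)=K^2+j^2+j$. By Section \ref{sec:shear} the number is the same for $\ve=9j^{-1/2}$, and there
$$
\ell(\ve)=K^2+j^2-\tfrac{81}8j+j+O(1)<K^2+j^2-9j.
$$

To prove the claim, let $g$ be an eigenfunction with eigenvalue $K^2+j^2m+\zeta$, where $\Re\zeta=j$. Put
$\phi=(K^2-\p_y^2)^{-1}g$ and $h(y)=\sqrt{m-i\ve\cos y}$. By \eqref{eq:sector},
\begin{equation}\label{eq:ode}
-g''-j^2h^2g=\zeta g+i\gamma\ve j^2\cos y\,\phi,\qquad -\phi''+K^2\phi=g.
\end{equation}
By Section \ref{sec:tail}, $g$ and $\phi$ are entire. So \eqref{eq:ode} holds in the strip $|\Im y|\le2$, where
$h$ is holomorphic and $h=1+O(\ve)$.

Let $Z(y)=\int_0^yh$. By \eqref{eq:m}, $Z(y)-y$ is $2\pi$-periodic, and it is $O(\ve)$ together with its
derivative. By the contraction principle, $Z$ has a holomorphic inverse $Y$ on $|\Im z|<1$, and $Y(z)-z$ is
$2\pi$-periodic and $O(\ve)$. We have $Y'=1/h(Y)$. For real $z$, put
$$
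a=(Y')^{-1/2},\qquad \beta=a''/a,\qquad \tilde g=a\,g(Y),\qquad\tilde\phi=a\,\phi(Y).
$$
These are periodic functions, and Cauchy's estimates give $Y'=1+O(\ve)$ and $\beta=O(\ve)$.
Since $2a'Y'+aY''=0$, we have $\tilde g''=\beta\tilde g+aY'^2g''(Y)$, and likewise for $\tilde\phi$.
Thus \eqref{eq:ode} becomes
\begin{align*}
-\tilde g''-j^2\tilde g-\zeta\tilde g&=\big(\zeta(Y'^2-1)-\beta\big)\tilde g+i\gamma\ve j^2Y'^2\cos Y\,\tilde\phi,\\
-\tilde\phi''+(K^2Y'^2+\beta)\tilde\phi&=Y'^2\tilde g.
\end{align*}
Take the real part of the scalar product of the second equation with $\tilde\phi$ in $L^2(\T)$. This gives
$\|\tilde\phi\|\le4K^{-2}\|\tilde g\|$. As $j\le K$ and $|\zeta|\ge j$, the right side of the first equation then has
norm at most $C\ve|\zeta|\,\|\tilde g\|$.

On the other hand, $|n^2-j^2-j|\ge j$ for every integer $n$, so that $|n^2-j^2-\zeta|\ge|\zeta|$. By
Plancherel's identity, the left side has norm at least $|\zeta|\,\|\tilde g\|$. For large $j$ we have $C\ve<1$, and
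hence $\tilde g=0$. Then $g$ vanishes on a curve, so $g=0$. This contradiction proves the claim.
\end{proof}

\subsection{Crossing a gap}
Half-integers are regular levels for $L_0$. For each large half-integer $\la$ we now find two states. One
lies below $\la$ without the shear, and above a level $\ell$ with it. The other lies below $\ell$ with the shear,
and above $\la+1$ without it.

\begin{lemma}\label{le:cross}
For every sufficiently large $\la\in\mathbf Z+\frac12$ there are integers $p,K\ge1$, an amplitude $A>0$, a regular
level $\ell$ for $L_A$, and nonzero $\xi_\la\in H_p$, $\eta_\la\in H_K$, such that
\begin{align}
\Pi_{0,\la}\xi_\la&=\xi_\la,& \Pi_{A,\ell}S_A^+e^\De\xi_\la&=0,\label{eq:xi}\\
\Pi_{A,\ell}\eta_\la&=\eta_\la,& \Pi_{0,\la+1}S_A^-\eta_\la&=0.\label{eq:eta}
\end{align}
Moreover $p^2<\la$, and as $\la\to\infty$ we have $A\to0$, $p\to\infty$ and $\ell\to\infty$.
\end{lemma}

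\begin{proof}
Let $K=\lfloor\sqrt\la\rfloor-1$, so that $2K+1\le\la-K^2<4K+4$. Define $p$ by
$$
K^2+p^2<\la<K^2+(p+1)^2,
$$
and let $j=p+2$. For large $\la$ we have $\sqrt K\le p<j\le3\sqrt K$. Put $A=9j^{3/2}/K$. Then
$A\le50K^{-1/4}<1$. Choose a regular level $\ell$ for $L_A$ with
$$
K^2+p^2-2p<\ell<K^2+p^2-p.
$$

Consider $H_p$ first. The level $\ell$ lies between $p^2+(K-1)^2$ and $p^2+K^2$, at distance more than $p$ from
both. For amplitudes between $0$ and $A$, the spectrum on $H_p$ stays within $pA<p$ of the set $\{p^2+n^2\}$.
Hence $\dim\Pi_{A,\ell}H_p=K-1$. Since $\dim\Pi_{0,\la}H_p\ge K$, the operator $\Pi_{A,\ell}S_A^+e^\De$ has a
nonzero kernel in $\Pi_{0,\la}H_p$. This gives $\xi_\la$.

Now consider $H_K$. We have $j^2-9j=p^2-5p-14<p^2-2p$, so Lemma \ref{le:count} gives
$\dim\Pi_{A,\ell}H_K\ge j$. Since $K^2+j^2>\la+1$, we have $\dim\Pi_{0,\la+1}H_K\le j-1$. So
$\Pi_{0,\la+1}S_A^-$ has a nonzero kernel in $\Pi_{A,\ell}H_K$. This gives $\eta_\la$.
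\end{proof}

\section{Moving a solution into the high-frequency tails}\label{sec:move}

A {\it kick} is a stream function on $[0,1]\times\T^2$ which is a finite sum of terms $a(t)\cos(m\cdot\x)$
and $a(t)\sin(m\cdot\x)$, with $a\in C_c^\infty(0,1)$. Let $S(\Psi)$ be the solution operator of
\eqref{eq:lin} over $[0,1]$. For $\xi\in H$, the derivative of $S(\Psi)\xi$ at $\Psi=0$ is
$$
D_\xi\Psi=-\int_0^1e^{(1-t)\De}\B(\Psi(t))e^{t\De}\xi\,dt.
$$

\begin{lemma}\label{le:kick}
Let $K\ge1$, and let $\xi\in H_K$ and $\chi\in H$ be nonzero. Assume that at least one of them is a
trigonometric polynomial, and that $\langle e^\De\xi,\chi\rangle=0$. Then
$\langle D_\xi\Psi,\chi\rangle\ne0$ for some kick $\Psi$.
\end{lemma}

The proof is given in Section \ref{sec:kick}. We first use the lemma to carry out the construction.

\subsection{One step}
A {\it step} is a quadruple $(A,\ell,\xi,\eta)$ with the following properties.
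\begin{itemize}
\item[(i)] $A\ge0$, and $\ell\ge1$ is a regular level for $L_A$.
\item[(ii)] $\xi$ is a nonzero element of some $H_K$, and $\eta\in H$. If $A\ne0$, then $\xi$ is a trigonometric polynomial.
\item[(iii)] $\Pi_{A,\ell}S_A^+e^\De\xi=0$ and $\Pi_{A,\ell}\eta=\eta$.
\end{itemize}
We say that the step leads from $\xi$ to $\xi'=S_A^-\eta$.

Given a kick and $T>0$, we form a stream function on $[0,T+3]$. It equals the kick on $[0,1]$. Then it switches
on the shear $-A\sin y$ during $[1,2]$, keeps it during $[2,T+2]$, and switches it off during $[T+2,T+3]$, as in
Section \ref{sec:shear}. This function is smooth, and vanishes near both endpoints.

\begin{lemma}\label{le:step}
For every step there are a neighborhood $\N$ of $\xi$ in $H$, with $0\notin\N$, and constants $C,\delta,T_0>0$ with
the following property. For all $\om(0)\in\N$ and $T\ge T_0$ there is a kick $\Psi$, with
\begin{equation}\label{eq:small}
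\sup_t\|\p_t^i\Psi(t)\|_\ell\le1/\ell\qquad\text{for } 0\le i\le\ell,\end{equation}
such that the solution of \eqref{eq:lin} on $[0,T+3]$ satisfies
\begin{align}
\|\om(t)\|&\le Ce^{-\ell t},\qquad 0\le t\le T+3,\label{eq:during}\\
\|e^{\ell T}\om(T+3)-\xi'\|&\le Ce^{-\delta T}.\label{eq:after}
\end{align}
If $A=0$, then in addition $\Pi_{0,\ell}\,\om(T+3)=e^{-\ell T}\xi'$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{A,\ell}$. We first show that $\Pi S_A^+D_\xi$ maps the space of kicks onto $\Pi H$.
Otherwise, some nonzero $z\in\Pi H$ is orthogonal to its range. Let $\chi=(S_A^+)^*\Pi^*z$. We have $\Pi^*z\ne0$, because
$\langle\Pi^*z,z\rangle=\|z\|^2$. So $\chi\neq0$ by backward uniqueness. By (iii), $\langle e^\De\xi,\chi\rangle=0$. If
$A\ne0$, then $\xi$ is a trigonometric polynomial, and if $A=0$, then $\chi=e^\De z$ is one. Since $\chi$ is orthogonal
to the range of $D_\xi$, this contradicts Lemma \ref{le:kick}.

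Choose kicks $\Psi_1,\dots,\Psi_d$ which are mapped to a basis of $\Pi H$. The smooth map
$$
\R^d\times H\ni(c,\om_0)\mapsto\Pi S_A^+S\Big(\sum_ic_i\Psi_i\Big)\om_0\in\Pi H
$$
vanishes at $(0,\xi)$, and its derivative in $c$ is invertible there. By the implicit function theorem, there are a
ball $\N$ around $\xi$, not containing $0$, and $\rho>0$ with the following property. For all $\om(0)\in\N$ and
$\zeta\in\Pi H$ with $\|\zeta\|\le\rho$, there is $c$ such that $\Psi=\sum c_i\Psi_i$ satisfies \eqref{eq:small} and
$\Pi\om(2)=\zeta$. For these choices, $\|\om(t)\|\le C$ on $[0,2]$.

We take $\zeta=e^{-\ell T}e^{TL_A}\eta$. By \eqref{eq:dich}, $\|\zeta\|\le Ce^{-\delta T}\le\rho$ for
$T\ge T_0$. For $0\le s\le T$,
$$
\om(2+s)=e^{-\ell T}e^{(T-s)L_A}\eta+e^{-sL_A}(I-\Pi)\om(2).
$$
By \eqref{eq:dich}, the first term has norm at most $Ce^{-\ell s}$, and the second at most $Ce^{-(\ell+\delta)s}$. In particular,
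$\|e^{\ell T}\om(T+2)-\eta\|\le Ce^{-\delta T}$. The last unit of time changes norms by at most a bounded factor, and
$\om(T+3)=S_A^-\om(T+2)$. This proves \eqref{eq:during} and \eqref{eq:after}. If $A=0$, then $S_0^-$ commutes
with $\Pi$, which gives the last assertion.
\end{proof}

\subsection{The induction}\label{sec:ind}
Fix a large half-integer $\la_0$. For $\la=\la_0,\la_0+1,\dots$, Lemma \ref{le:cross} provides two steps,
\begin{equation}\label{eq:chain}
(A,\ \ell,\ \xi_\la,\ \eta_\la)\qquad\text{and}\qquad
(0,\ \la+1,\ S_A^-\eta_\la,\ e^{-\De}\xi_{\la+1}).
\end{equation}
Condition (iii) follows from \eqref{eq:xi} and \eqref{eq:eta}, and $S_A^-\eta_\la\ne0$ by backward uniqueness.
The first step leads from $\xi_\la$ to $S_A^-\eta_\la$, and the second leads from there to $\xi_{\la+1}$. So we have an
infinite chain of steps which starts at $\xi_{\la_0}$. We may also prefix to it any step which leads to $\xi_{\la_0}$.

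\begin{proposition}\label{prop:chain}
The starting point of such a chain has a neighborhood $\N_1$ with the following property. For every $a_1>0$ and
$\om(0)\in a_1\N_1$ there is an admissible, fading $\Psi$ on $[0,\infty)\times\T^2$, vanishing near $t=0$, for which the
solution of \eqref{eq:lin} satisfies $\om(t)\ne0$ for all $t$ and
$$
\lim_{t\to\infty}\frac1t\log\|\om(t)\|=-\infty.
$$
For every $N$ there is $t_N$ with $P_{\le N}\om(t_N)=0$. For the chain \eqref{eq:chain} itself, and each $R$, we have
$\sup_t\|\Psi(t)\|_R\to0$ as $\la_0\to\infty$.
\end{proposition}

\begin{proof}
Let $\ell_n$ be the level of the $n$-th step, and let $\N_n$, $C_n$ be given by Lemma \ref{le:step}. These depend only
on that step, and $\ell_n\to\infty$. Put $s_1=0$.

Suppose that $\Psi$ has been defined up to time $s_n$, and that $\om(s_n)\in a_n\N_n$. Apply Lemma \ref{le:step} to
$\om(s_n)/a_n$, with a large $T=T_n\ge1$, and set
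$$
s_{n+1}=s_n+T_n+3,\qquad a_{n+1}=a_ne^{-\ell_nT_n}.
$$
By \eqref{eq:after}, we can take $T_n$ so large that $\om(s_{n+1})\in a_{n+1}\N_{n+1}$, and also
$$
a_{n+1}C_{n+1}\le e^{-\ell_ns_{n+1}/2}.
$$
This defines $\Psi$ for all $t\ge0$. For $s_{n+1}\le t\le s_{n+2}$, \eqref{eq:during} gives
$$
\|\om(t)\|\le a_{n+1}C_{n+1}e^{-\ell_{n+1}(t-s_{n+1})}\le e^{-\min(\ell_n,\ell_{n+1})t/2},
$$
which is the required decay. Since $\om(s_n)\neq0$ for all $n$, the solution never vanishes.

At the end of the second step in \eqref{eq:chain}, $\Pi_{0,\la+1}\om$ is a multiple of $\xi_{\la+1}$. That vector lies in
some $H_p$ with $p^2<\la+1$. So at this time $\hat\om_k=0$ for $|k|<p$, and $p\to\infty$ with $\la$.

The assertions about $\Psi$ follow from \eqref{eq:small}, from $A\to0$ and $\ell\to\infty$, and from the fact that the
function $r$ is fixed.
\end{proof}

\subsection{Proof of Lemma \ref{le:kick}}\label{sec:kick}
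Suppose that $\langle D_\xi\Psi,\chi\rangle=0$ for all kicks. Then
$$
\int_{\T^2}\big(\B(e^{-im\cdot\x})e^{t\De}\xi\big)\,e^{(1-t)\De}\chi\,d\x=0
$$
for all $m$ and $0<t<1$. By \eqref{eq:symbol}, this means that
$$
\sum_{k+k'=m}b(k,k')\,\hat\xi_k\hat\chi_{k'}\,e^{-|k'|^2}e^{(|k'|^2-|k|^2)t}=0,
$$
where
$$
b(k,k')=(k'\times k)\Big(1-\gamma\frac{|k+k'|^2}{|k|^2}\Big).
$$
Each of these sums is finite, so the terms with a given exponent $|k'|^2-|k|^2$ add up to zero.

One of the two functions is a trigonometric polynomial. From its Fourier support, keep the points of largest
modulus. From the Fourier support of the other function, keep the points of smallest modulus. Denote the points kept by $Q$ for
$\xi$, and by $Q'$ for $\chi$. The pairs in $Q\times Q'$ are exactly those for which the exponent takes one of its extreme
values. Hence
\begin{equation}\label{eq:shell}
\sum_{\substack{k\in Q,\ k'\in Q'\\k+k'=m}}b(k,k')\,\hat\xi_k\hat\chi_{k'}=0\qquad\text{for all } m.
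\end{equation}
Since $\xi\in H_K$, the set $Q$ consists of the four points $(\pm K,\pm j)$, for some $j\ge1$.

\subsubsection{$Q'\subset\tau Q$ for some $\tau>0$}
Let $k'\in Q'$, and let $k\in Q$ maximize $k\cdot k'$. Then $k\cdot k'>0$. Taking the scalar product with $k'$, we see that
$k+k'$ has no other decomposition in $Q+Q'$. So $b(k,k')=0$. Since $|k+k'|>|k|$, this forces $k'\times k=0$. Thus
$k'=\tau k$, where $\tau$ is the ratio of the radii of $Q'$ and $Q$.

\subsubsection{$\tau=1$}
Otherwise the four numbers $\pm1\pm\tau$ are distinct, and every point of $Q+Q'$ has a unique decomposition. Then
$b=0$ on $Q\times Q'$. Take $k'\in Q'$ and $k\in Q$ not parallel to $k'$. From $b(\pm k,k')=0$ we get $\gamma=1$ and
$|k'+k|=|k'-k|=|k|$. The parallelogram law gives $k'=0$, which is false.

\subsubsection{Conclusion}
Let $k,k'$ be adjacent vertices of the rectangle $Q$. Their sum is $(\pm2K,0)$ or $(0,\pm2j)$, and its only
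decompositions in $Q+Q$ are $(k,k')$ and $(k',k)$. We have $b(k',k)=-b(k,k')$. This number is nonzero, because
$j^2\ne3K^2$ and $K^2\ne3j^2$. So \eqref{eq:shell} gives $\hat\xi_k\hat\chi_{k'}=\hat\xi_{k'}\hat\chi_k$.
It follows that $\hat\chi=c\,\hat\xi$ on $Q$, for some $c\ne0$.

By the choice of $Q$ and $Q'$, the Fourier supports of $\xi$ and $\chi$ meet only in $Q$. Therefore
$\langle e^\De\xi,\chi\rangle$ is a nonzero multiple of $\sum_{k\in Q}|\hat\xi_k|^2$. This contradicts the
hypothesis, and the lemma is proved. \qed

\section{Superexponential decay for the advection-diffusion equation}

In this section we prove Theorem \ref{th:1}, so $\gamma=0$. For $\theta_0=\xi_{\la_0}$ with $\la_0$ large, Proposition
\ref{prop:chain} gives the last assertion of the theorem. For a general $\theta_0$, it is enough to bring the solution into
$a\N_1$ for some $a>0$, in finite time. We must use a stream function which is admissible and vanishes near the final time.

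We use the following theorem of Brenier and Gangbo \cite{BG}. Let $\varpi$ be a probability measure on the product of two
copies of the square $[-\pi,\pi]^2$, whose marginals are the normalized Lebesgue measure $dm$. Then there are smooth, time
dependent, divergence free fields, compactly supported in the open square, whose time-one maps $\Phi_n$ satisfy
$$
\int\varphi(\Phi_n(\x'),\x')\,dm(\x')\to\int\varphi\,d\varpi\qquad\text{for every continuous }\varphi.
$$

Let $\xi=e^{-\De}\xi_{\la_0}$, a trigonometric polynomial, and let
$b=\operatorname{sgn}\theta_0-\int\operatorname{sgn}\theta_0\,dm$. For small $\delta>0$, the measure
$$
d\varpi=\big(1+\delta\,\xi(\x)b(\x')\big)\,dm(\x)\,dm(\x')
$$
is of the above kind. Since composition with $\Phi_n^{-1}$ is an isometry of $L^2$, we may approximate by continuous
functions, and obtain
$$
\theta_0\circ\Phi_n^{-1}\rightharpoonup a\xi\quad\text{weakly in }L^2,\qquad a=\delta\int|\theta_0|\,dm>0.
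$$
The operator $e^\De$ is compact. So we can fix $n$ with $e^\De(\theta_0\circ\Phi_n^{-1})$ in the open set $a\N_1$.

Let $v$ be the field which generates $\Phi_n$. After a change of time, it vanishes near $t=0$ and $t=1$. It has a periodic
stream function. Use the velocity $\tau^{-1}v(t/\tau)$ on $[0,\tau]$, followed by zero velocity for one unit of time. Then
$\theta(\tau)$ is the solution at time $1$ with velocity $v$ and diffusivity $\tau$. This converges in $L^2$ to
$\theta_0\circ\Phi_n^{-1}$ as $\tau\to0$. Hence $\theta(\tau+1)\in a\N_1$ for small $\tau$.

Finally, the solution depends continuously on the velocity in the uniform norm. So we may replace the stream function by a
sufficiently long partial sum of its Fourier series, which is admissible. Proposition \ref{prop:chain}, applied from time
$\tau+1$ on, completes the proof. \qed

\section{Non-existence of inertial manifolds for the Navier--Stokes equations}\label{sec:ns}

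From now on $\gamma=1$. We need a solution of \eqref{eq:lin} which is bounded also as $t\to-\infty$.

\subsection{An unstable mode of high frequency}

\begin{lemma}\label{le:unst}
Let $K\ge4$ and $M=2K$. For sufficiently large $E$, equation \eqref{eq:lin} with $\Psi=-(E/M)\sin My$ has a solution
$e^{\sigma t}\om_*$, with $\sigma>0$ and $\om_*\in H_K\setminus\{0\}$.
\end{lemma}

\begin{proof}
We follow the method of \cite{MS}. Here $\B(\Psi)=E\cos My\,\p_x(1+M^2\De^{-1})$. For $n\in\mathbf Z$ put
$$
\Lambda_n=K^2+(1+nM)^2,\qquad\beta_n=1-\frac{M^2}{\Lambda_n},\qquad
\alpha_n=\frac{2(\sigma+\Lambda_n)}{KE\beta_n}.
$$
Then $\beta_0<-1$, and $0<\beta_n<1$ for $n\ne0$. The function $e^{\sigma t}e^{iKx}g(y)$, with
$$
g(y)=\sum_n(-i)^n\beta_n^{-1}d_ne^{i(1+nM)y},
$$
solves \eqref{eq:lin} if
\begin{equation}\label{eq:three}
\alpha_nd_n=d_{n-1}-d_{n+1},\qquad n\in\mathbf Z.
\end{equation}
For $n\ge1$ and $\sigma\ge0$, define the continued fractions
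$$
\rho_{\pm n}=\cfrac1{\alpha_{\pm n}+\cfrac1{\alpha_{\pm(n+1)}+\cdots}}.
$$
Their entries are positive and tend to infinity. So they converge, depend continuously on $\sigma$, and satisfy
$0<\rho_{\pm n}\le1/\alpha_{\pm n}$. Put
$$
d_0=1,\qquad d_n=\rho_1\cdots\rho_n,\qquad d_{-n}=(-1)^n\rho_{-1}\cdots\rho_{-n}.
$$
This sequence decays faster than any exponential, and satisfies \eqref{eq:three} for $n\ne0$. For $n=0$, the equation reads
$|\alpha_0|=\rho_1+\rho_{-1}$.

Let $\sigma=0$, and take $E$ so large that $\alpha_1\alpha_2\le1$. Since $\Lambda_2>2\Lambda_0$,
$$
\rho_1\ge\frac{\alpha_2}{1+\alpha_1\alpha_2}\ge\frac{\Lambda_2}{KE}>\frac{2\Lambda_0}{KE}\ge|\alpha_0|.
$$
As $\sigma\to\infty$, we have $|\alpha_0|\to\infty$ and $\rho_{\pm1}\to0$. So the equation for $n=0$ has a root $\sigma>0$.

The operator $\B(\Psi)$ commutes with the reflection $y\to-y$. Hence we may take
$\om_*=\Re\big(e^{iKx}(g(y)-g(-y))\big)$. This is nonzero, because $1\not\equiv-1\pmod M$.
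\end{proof}

\subsection{Proof of Theorem \ref{th:2}}
Fix $\la_0$ as in Section \ref{sec:ind}, and an integer $K\ge4$ with $K^2>\la_0$. For $t\le-1$, take $\Psi$ and
$\om=e^{\sigma t}\om_*$ from Lemma \ref{le:unst}. For $-1\le t\le0$, take $\Psi=-r(-t)(E/M)\sin My$, and continue $\om$ by
\eqref{eq:lin}. Then $\om(0)\in H_K$, and $\om(0)\neq0$ by backward uniqueness. As $K^2>\la_0$, the quadruple
$$
(0,\ \la_0,\ \om(0),\ e^{-\De}\xi_{\la_0})
$$
is a step, and it leads to $\xi_{\la_0}$. Prefix it to the chain \eqref{eq:chain}, and use Proposition \ref{prop:chain} to
continue $\Psi$ and $\om$ for $t\ge0$.

We now have an admissible, fading $\Psi$ on $\R\times\T^2$, and a solution $\om$ with
$\sup_te^{\kappa t}\|\om(t)\|<\infty$ for every $\kappa\ge0$. By Proposition \ref{prop:tail} with $\kappa=0$ and $\kappa=1$,
the function $\om$ is admissible and fades.

Let $U=\nabla^\perp\Psi$ and $w=\nabla^\perp\De^{-1}\om$, and let $\mathbb P$ be the Leray projection. Equation
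\eqref{eq:lin} is the curl of
$$
w_t-\De w+\mathbb P\big((U\cdot\nabla)w+(w\cdot\nabla)U\big)=0.
$$
All terms here are divergence free with mean zero, so this equation holds as well. It follows that both $u_+=U+w$ and
$u_-=U-w$ solve \eqref{eq:ns} with the same force
$$
f=U_t-\De U+\mathbb P\big((U\cdot\nabla)U+(w\cdot\nabla)w\big).
$$
By \eqref{eq:alg}, the fields $f$ and $u_\pm$ are admissible and fade. The difference $u_+-u_-=2w$ has the same Fourier support as
$\om$, and $\|w\|\le\|\om\|$. So the remaining assertions follow from Proposition \ref{prop:chain}. \qed

\subsection{Proof of Corollary \ref{cor:1}}
Choose smooth functions $\varphi_i$, $i\ge1$, equal to $1$ on $[-i,i]$ and supported in $[-i-1,i+1]$, with each derivative
bounded independently of $i$. Put
$$
F(t)=\sum_{i\ge1}\Big((\varphi_if)(t-4^i)+(\varphi_if)(t+4^i)\Big).
$$
The terms have disjoint supports, so $F$ is admissible. Consider either the force $f$ on $I=\R$, or the force $F$ on a
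half-line $I$. In both cases, for every large $i$, the set $I$ contains an interval on which the force is a translate of
$f|_{[-i,i]}$. On that interval, the corresponding translates of $u_\pm$ are solutions.

Suppose that $\M(t)$ satisfies (a) and (b), and let $\rho=\sup_t\max_\pm\|u_\pm(t)\|$. Fix $N$, and let $i>|t_N|$ be large. By
(b), both $u_+(t_N)$ and $u_-(t_N)$ lie within $\alpha_\rho(t_N+i)$ of one and the same set $\M(t)$. By (a),
$$
\|w(t_N)\|\le\|Pw(t_N)\|+(1+\|P\|)\,\alpha_\rho(t_N+i).
$$
Letting $i\to\infty$, we find that the unit vectors $e_N=w(t_N)/\|w(t_N)\|$ satisfy $\|Pe_N\|\ge1$. But $P_{\le N}e_N=0$, so
$e_N$ tends weakly to zero. Since $P$ has finite rank, $\|Pe_N\|\to0$. This contradiction proves the corollary. \qed

\end{document}
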